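\documentclass[12pt]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Sym}{Sym}

\title{Birationally Superrigid Deformations of Rational Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A smooth deformation of a rational variety is rationally connected, but in
dimension at least four it need not be rational. We show that it can even be
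birationally superrigid. For every $n\geq 4$, we construct a smooth projective
family of complex $n$-folds over a connected curve in which one fibre is
rational, while all but countably many fibres are birational to birationally
superrigid Mori fibre spaces. In particular, being birational to a conic bundle
is not a deformation invariant in any dimension $n\geq 4$.
\end{abstract}

\maketitle

\section{Introduction}

Every rationally connected complex variety is birational to a Mori fibre space.
A Mori fibre space is \textit{birationally superrigid} if every birational map
from it to a Mori fibre space respects the fibrations and is an isomorphism on
generic fibres. Smooth quartic threefolds have this property \cite{IM}, as do
conic bundles with large discriminant \cite{Sarkisov}; see \cite{Pukhlikov} for
many other examples. Rational varieties lie at the opposite extreme, since
they admit Mori fibre structures of every relative dimension.

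A basic problem is to decide how much birational geometry is preserved in a
smooth projective family. Rational connectedness is preserved \cite{KMM}, and
rationality passes from very general fibres to special ones \cite{KT}. On the
other hand, B.~Hassett, A.~Pirutka and Yu.~Tschinkel found a smooth family of
quadric surface bundles over $\PP^2$ with both rational and irrational members
\cite{HPT}. S.~Schreieder extended this to quadric bundles of higher dimension
\cite{Schreieder}. Smooth cubic fourfolds form another such family, by work of
L.~Katzarkov, M.~Kontsevich, T.~Pantev and T.~Y.~Yu \cite{KKPY}.

In all these families, the irrational members keep much of the flexibility of
projective space. Each of them is birational to a conic bundle, and each has
Mori fibre structures of different relative dimensions. Birational rigidity is
known to vary in families of singular varieties. For instance, smooth quartic
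threefolds degenerate to singular rational ones, and I.~Cheltsov and
M.~Grinenko used nodal Fano threefolds to show that rigidity is not an open
condition \cite{CG}. These results leave the following question for smooth
families.

\begin{question}
\label{question:main}
Let $X$ be a smooth projective deformation of a smooth rational variety. Must
$X$ be birational to a conic bundle? Can $X$ be birational to a birationally
superrigid Mori fibre space?
\end{question}

In dimensions one and two, $X$ is itself rational. We settle both parts of the
question in every dimension at least four.

\begin{theorem}
\label{thm:main}
For every integer $n\geq 4$, there is a smooth projective morphism
$\mathcal{X}\to\Gamma$ to a smooth connected complex curve, with connected
fibres of dimension $n$, such that:
\begin{enumerate}
\item some fibre is rational;
\item all but countably many fibres are birational to birationally superrigid
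Mori fibre spaces of relative dimension two.
\end{enumerate}
\end{theorem}

\begin{corollary}
\label{cor:conic}
In every dimension $n\geq 4$, some smooth projective rational variety deforms
smoothly to a variety that is not birational to a conic bundle, and in
particular is not ruled.
\end{corollary}

The fibres of $\mathcal{X}\to\Gamma$ are diffeomorphic and have the same
Gromov--Witten invariants. So these data alone cannot distinguish a rational
variety from one with a superrigid model.

Our examples are fibred in del Pezzo surfaces of degree six. Such a surface is
rational as soon as it has a rational point. If instead all its closed points
have degree divisible by six, it admits no Sarkisov links at all; this is part
of V.~Iskovskikh's classification of links between surfaces \cite{Iskovskikh}.
The proof has two ingredients. The first, Theorem~\ref{thm:criterion}, carries
superrigidity from the generic fibre to the total space. It rests on
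C.~Birkar's boundedness theorems. The idea of using these theorems to exclude
Sarkisov links over a base of small dimension is taken from work of J.~Blanc,
S.~Lamy and S.~Zimmermann \cite{BLZ}.

The second ingredient, Proposition~\ref{prop:family}, is a smooth family in
which the index of the generic fibre drops from six to one. Its closest
predecessor is the family of cubic fourfolds fibred in sextic del Pezzo
surfaces studied by N.~Addington, Hassett, Tschinkel and
A.~V\'arilly-Alvarado \cite{AHTV}. There the only obstruction to a section is a
Brauer class of order three on a K3 surface, and it vanishes for special
members. We need obstructions of orders two and three to vanish together. For
the one of order three, we deform a Severi--Brauer scheme along with its base,
as in A.~J.~de~Jong's work on the period-index problem \cite{deJong}.

Section~\ref{sect:prelim} states the results from birational geometry that we
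use. Section~\ref{sect:criterion} proves the rigidity criterion. In
Section~\ref{sect:ex}, we construct the families and prove
Theorem~\ref{thm:main} and Corollary~\ref{cor:conic}.

\section{Preliminaries}
\label{sect:prelim}

Varieties are irreducible and defined over $\C$ unless another field is named.
A property holds for a \textit{very general} point if it holds outside a
countable union of proper closed subsets.

A \textit{Mori fibre space} is a surjective morphism $X\to B$ of normal
projective varieties, with connected fibres and $\dim B<\dim X$, such that $X$
is $\Q$-factorial and terminal, $-K_X$ is ample over $B$, and $\rho(X/B)=1$. A
birational map between Mori fibre spaces $X\to B$ and $X'\to B'$ is
\textit{square} if it lies over a birational map $B\dashrightarrow B'$ and
induces an isomorphism of generic fibres. Thus $X\to B$ is birationally
superrigid when every birational map from $X$ to a Mori fibre space is square.
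A projective variety $V$ with terminal singularities is \textit{weak Fano} if
$-K_V$ is nef and big.

We use the Sarkisov program of C.~Hacon and J.~McKernan \cite{HM} in the
following form.

\begin{theorem}[{\cite[Section 3 and Theorem 4.28]{BLZ}}]
\label{thm:Sarkisov}
Every birational map between Mori fibre spaces is a composition of Sarkisov
links and isomorphisms of Mori fibre spaces. For a Sarkisov link from
$X_1\to B_1$ to $X_2\to B_2$, there are surjective morphisms with connected
fibres $Y\to T$ and $B_i\to T$, and birational contractions
$Y\dashrightarrow X_i$ over $T$ inducing the link, such that:
\begin{enumerate}
\item $Y$ is projective, $\Q$-factorial and terminal, and $\rho(Y/T)=2$;
\item a general fibre of $Y\to T$ is isomorphic in codimension one to a
terminal weak Fano variety;
\item if $\dim B_i>\dim T$, then $Y\dashrightarrow X_i$ is an isomorphism in
codimension one.
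\end{enumerate}
\end{theorem}

Here a \textit{birational contraction} is a birational map whose inverse
contracts no divisor. We say that the link is \textit{over} $T$. In the
language of \cite{BLZ}, the morphism $Y\to T$ is the rank two fibration
associated to the link.

\begin{theorem}[{\cite[Theorem 1.2]{BirkarA}, \cite[Corollary 1.2]{BirkarB}}]
\label{thm:Birkar}
Fix a positive integer $n$.
\begin{enumerate}
\item There is an integer $r>0$ such that $|-rK_V|$ defines a birational map for
every terminal weak Fano variety $V$ of dimension at most $n$.
\item Consider the projective varieties $V$ of dimension at most $n$ that carry
a big boundary $\Delta$ with $(V,\Delta)$ a $\frac12$-lc pair and
$K_V+\Delta\sim_{\Q}0$. There is a projective morphism of schemes of finite
type over $\C$ having all these varieties among its fibres.
\end{enumerate}
\end{theorem}

Let $F$ be a smooth del Pezzo surface of degree six, or \textit{sextic del Pezzo
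surface}, over a field $K$ of characteristic zero. Over $\overline{K}$, it is
the blowup of $\PP^2$ at three non-collinear points, and its six lines generate
the Picard group. Up to automorphisms of $\PP^2$, there are exactly two
birational morphisms $F_{\overline{K}}\to\PP^2$, each contracting three of the
lines. In a smooth family of sextic del Pezzo surfaces, these two contractions
define an \'etale double cover of the base, which we call the
\textit{associated double cover}. For a fibration with generic fibre $F$, we use
the same name for this cover over a dense open subset of the base.

If $F$ has a $K$-point, then it is $K$-rational \cite{Manin} (see also
\cite[Theorem 2.1]{VA}). The \textit{index} of $F$ is the greatest common
divisor of the degrees of its closed points. It divides $K_F^2=6$. A Galois
orbit of $j$ lines meets $-K_F$ in a zero-cycle of degree $j$. So if the index
is six, the Galois group permutes the lines transitively. In that case $F$ has
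Picard number one and the associated double cover is irreducible.

The \textit{covering genus} of a variety $Z$ is the least $g$ such that $Z$ is
dominated by a family of irreducible curves of geometric genus at most $g$. It
is a birational invariant. Curves move in countably many families, so the
covering genus is at most $g$ unless all curves of geometric genus at most $g$
lie in a countable union of proper closed subsets. If $Z$ is smooth and
projective and $C$ is a general member of a dominant family of curves, then the
normal sheaf of the map from the normalization of $C$ to $Z$ is generically
generated by sections. Its degree is therefore nonnegative, which gives
\begin{equation}
\label{eq:genus}
\tag{I}
2g(C)-2\geq K_Z\cdot C .
\end{equation}

\section{A rigidity criterion for sextic del Pezzo fibrations}
\label{sect:criterion}

The goal of this section is the following criterion. It depends only on the
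generic fibre, so we will never need to describe the singular fibres of a Mori
model.

\begin{theorem}
\label{thm:criterion}
For every $n\geq 3$, there is a constant $c(n)$ with the following property.
Let $X\to B$ be a Mori fibre space of dimension $n$ whose generic fibre is a
sextic del Pezzo surface of index six. If the associated double cover has
covering genus greater than $c(n)$, then $X\to B$ is birationally superrigid.
\end{theorem}

A link starting from $X\to B$ is over a variety $T$ with $\dim T\leq\dim B$. We
treat strict inequality and equality in turn.

\subsection{Links over a base of smaller dimension}

We first show that the varieties occurring in such links, together with their
del Pezzo fibrations, are bounded.

\begin{lemma}
\label{lem:bounded}
For every $n$, there are an integer $e$ and a projective morphism
$\mathcal{V}\to P$ of schemes of finite type, with a relatively very ample
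divisor $H$, satisfying the following. Let $V$ be a terminal projective variety
of dimension at most $n$ that is isomorphic in codimension one to a terminal
weak Fano variety. Then $V$ is isomorphic to a fibre of $\mathcal{V}\to P$.
Moreover, if $V\to G$ is a surjective morphism whose general fibre $F$ is a
sextic del Pezzo surface, then $H^2\cdot F\leq e$.
\end{lemma}

\begin{proof}
Let $V'$ be the weak Fano variety. By the basepoint-free theorem, $|-aK_{V'}|$
is free for some $a\geq 2$. Let $D'$ be a general member and $D$ its strict
transform on $V$. The pair $(V',\frac1aD')$ is $\frac12$-lc. The two pairs
$(V,\frac1aD)$ and $(V',\frac1aD')$ agree in codimension one and have
$\Q$-linearly trivial log canonical divisors, so they have the same
discrepancies. Since $D$ is big, Theorem~\ref{thm:Birkar}(2) provides the family
$\mathcal{V}\to P$. Fix $H$ on it. In the rest of the proof, ``bounded'' means
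bounded above in terms of $n$.

Put $d=\dim V$. The degree $H^d$ of $V$ is bounded. Adjunction on a general
curve section gives
$$-K_V\cdot H^{d-1}\leq (d-1)H^d+2 .$$
Let $r$ be as in Theorem~\ref{thm:Birkar}(1). Then $|-rK_V|$ defines a
birational map, because $V$ and $V'$ agree in codimension one. Let
$\mu\colon\widetilde{V}\to V$ resolve this map, and let $M$ be the pullback of
the hyperplane class to $\widetilde{V}$. The numbers
$s_i=M^i\cdot(\mu^*H)^{d-i}$ are positive integers, and
$s_1\leq -rK_V\cdot H^{d-1}$ is bounded. The sequence $s_i$ is log-concave
\cite[Section 1.6]{Lazarsfeld}, so $s_{d-1}\leq s_1^{d-1}$ is bounded too.

Set $b=ds_{d-1}+1$. Then $(bM)^d>d\,(bM)^{d-1}\cdot\mu^*H$, so $bM-\mu^*H$ is
big by Siu's criterion \cite[Theorem 2.2.15]{Lazarsfeld}. Pushing forward, we
find that $-brK_V-H$ is $\Q$-linearly equivalent to an effective divisor. A
general fibre $F$ does not lie in the support of this divisor, and
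$K_V|_F=K_F$. Comparing volumes on $F$ gives $H^2\cdot F\leq 6b^2r^2$, which is
bounded.
\end{proof}

\begin{proposition}
\label{prop:smallbase}
For every $n\geq 3$, there is a constant $c(n)$ with the following property.
Let $X\to B$ be a Mori fibre space of dimension $n$ whose generic fibre is a
sextic del Pezzo surface with irreducible associated double cover. If some
Sarkisov link starting from $X\to B$ is over a variety $T$ with
$\dim T<\dim B$, then this cover has covering genus at most $c(n)$.
\end{proposition}

\begin{proof}
Take $\mathcal{V}\to P$, $H$ and $e$ from Lemma~\ref{lem:bounded}. In the
relative Hilbert scheme of $\mathcal{V}\to P$, let $\mathcal{H}$ be the open
subset parametrizing sextic del Pezzo surfaces $F$ with $H^2\cdot F\leq e$,
with its reduced structure. Such a surface has $0<-K_F\cdot H\leq e+2$ by
adjunction. Hence only finitely many Hilbert polynomials occur, and
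$\mathcal{H}$ is of finite type. Let $\widetilde{\mathcal{H}}\to\mathcal{H}$ be
the double cover associated to the universal family.

Cover $\widetilde{\mathcal{H}}$ by finitely many affine open sets, each mapping
into an affine open subset of $P$. Embed each in an affine space so that its
fibres over $P$ are linear sections. By B\'ezout's theorem, the irreducible
components of these fibres have degree at most some number $e'$, which depends
only on $n$. Taking further linear sections, we see that a general point of a
positive-dimensional component lies on a curve of degree at most $e'$ in that
component. Such a curve has geometric genus at most $c(n)\coloneqq(e')^2$.

Now consider a link as in the statement. Let $B^\circ\subset B$ be a smooth dense
open subset over which $X$ is a smooth family of sextic del Pezzo surfaces, and
let $\widetilde{B}^\circ$ be the associated double cover. Let $V\to G$ be the
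fibre of $X\to B$ over a general point of $T$. Then $V$ is terminal, and
$G^\circ=G\cap B^\circ$ is smooth of positive dimension. By parts (2) and (3) of
Theorem~\ref{thm:Sarkisov}, $V$ is isomorphic in codimension one to a terminal
weak Fano variety. So $V\cong\mathcal{V}_p$ for some $p\in P$, and the fibres of
$V\to G$ define an injective morphism $G^\circ\to\mathcal{H}_p$.

Each fibre $F$ over $G^\circ$ has trivial normal bundle of rank $\dim G$ in $V$,
and $H^1(F,\OO_F)=0$. Thus the Hilbert scheme of $V$ is smooth of dimension
$\dim G$ at $[F]$. It follows that $G^\circ$ maps birationally onto an
irreducible component of $\mathcal{H}_p$. Associated double covers commute with
base change. Therefore each component of the preimage of $G^\circ$ in
$\widetilde{B}^\circ$ is birational to a component of
$\widetilde{\mathcal{H}}_p$.

We have shown that the curves of geometric genus at most $c(n)$ in
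$\widetilde{B}^\circ$ cover a dense open subset of the general fibre of
$\widetilde{B}^\circ\to T$. Their union is then not contained in a countable
union of proper closed subsets of $\widetilde{B}^\circ$. This proves the bound
on the covering genus.
\end{proof}

\subsection{Links over a base of the same dimension}

These links are controlled by the index of the generic fibre.

\begin{lemma}
\label{lem:samebase}
Let $X_1\to B_1$ be a Mori fibre space whose generic fibre $F$ is a sextic del
Pezzo surface of index six. Then every Sarkisov link starting from
$X_1\to B_1$ that is over a variety $T$ with $\dim T=\dim B_1$ is square.
\end{lemma}

\begin{proof}
We use the notation of Theorem~\ref{thm:Sarkisov}, and write $\eta$ for the
generic point of $T$. The morphism $B_1\to T$ is birational, so
$(X_1)_\eta=F$. The surfaces $Y_\eta$ and $(X_2)_\eta$ are terminal, hence
smooth. Birational contractions between smooth projective surfaces are
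morphisms, so we have birational morphisms $Y_\eta\to F$ and
$Y_\eta\to(X_2)_\eta$. By Theorem~\ref{thm:Sarkisov}(2), a general fibre of
$Y\to T$ is a weak del Pezzo surface, so $K_{Y_\eta}^2>0$.

Blowing up a closed point lowers $K^2$ by the degree of that point. Every
closed point of $F$ has degree at least $6=K_F^2$, so $Y_\eta\to F$ is an
isomorphism. Since $F$ has Picard number one, $Y_\eta\to(X_2)_\eta$ is also an
isomorphism. For the same reason, $F$ has no surjective morphism to a curve.
Hence $B_2\to T$ is birational, and the link is square.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Let $c(n)$ be the constant of Proposition~\ref{prop:smallbase}. That
proposition and Lemma~\ref{lem:samebase} show that every link starting from a
Mori fibre space satisfying the hypotheses of the theorem is square. The
hypotheses depend only on the generic fibre, so the target of the link
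satisfies them as well. By Theorem~\ref{thm:Sarkisov} and induction on the
number of links, every birational map from $X$ to a Mori fibre space is square.
\end{proof}

\section{Examples with a rational fibre}
\label{sect:ex}

We begin with a smooth family of fourfolds over $\PP^2$ in which the index of
the generic fibre jumps. The families of Theorem~\ref{thm:main} will be
pullbacks of this one. Throughout the section, $K=\C(\PP^2)$.

\begin{proposition}
\label{prop:family}
There are a smooth variety $U$, a point $u_0\in U$, a family
$(S_u\to\PP^2)_{u\in U}$ of double covers branched along smooth sextic curves,
and a smooth projective family of fourfolds $\mathcal{Y}\to U$ with a morphism
$\mathcal{Y}\to\PP^2$, such that:
\begin{enumerate}
\item for every $u\in U$, the generic fibre $F_u$ of $Y_u\to\PP^2$ is a sextic
del Pezzo surface over $K$, whose associated double cover has function field
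$\C(S_u)$;
\item $F_{u_0}$ has a $K$-point;
\item $F_u$ has index six for very general $u$.
\end{enumerate}
\end{proposition}

The surfaces $F_u$ will be linear sections of twisted forms of
$\PP^2\times\PP^2$. Let $S\to\PP^2$ be a double cover branched along a smooth
sextic, so that $S$ is a K3 surface. Write $\iota$ for the covering involution
and $h$ for the pullback of the class of a line. Given a Severi--Brauer scheme
$Q\to S$ of relative dimension two, put
$$W\coloneqq Q\times_S\iota^*Q .$$
This is a smooth projective sixfold. Its points are triples $(s,x,y)$ with
$x\in Q_s$ and $y\in Q_{\iota(s)}$, and it has an involution
$\tau(s,x,y)=(\iota(s),y,x)$. If $Q=\PP(E)$ is the bundle of lines in a vector
bundle $E$ of rank three, then the line bundle $\OO(1,1)$ on $W$ has a natural
$\tau$-linearization.

\begin{lemma}
\label{lem:deform}
There are a smooth variety $\Lambda$, a point $0\in\Lambda$, and an algebraic
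family of pairs $(S_\lambda,Q_\lambda)_{\lambda\in\Lambda}$ as above, together
with a $\tau$-linearized line bundle $\mathcal{L}$ on the total space of the
family $(W_\lambda)_{\lambda\in\Lambda}$, such that:
\begin{enumerate}
\item $Q_0=\PP(E)$ for a vector bundle $E$, and $\mathcal{L}|_{W_0}=\OO(1,1)$ as
linearized line bundles;
\item for very general $\lambda$, the class of $Q_\lambda$ in
$\Br(\C(S_\lambda))$ is nonzero.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $S_0$ be branched along the smooth sextic $q_3^2+z_0q_5=0$, where $z_0$ is a
coordinate and $q_3$, $q_5$ are general forms of degrees $3$ and $5$. The
preimage of the line $z_0=0$ has two components. Either one is a curve $D$ with
$D\cdot h=1$ and $D^2=-2$. The class of $D$ in $H^2(S_0,\Z/3)$ is not a multiple
of $h$. Indeed, if $D\equiv ah$, then intersecting with $h$ gives $a\equiv 2$,
and then $D^2\equiv 8\not\equiv-2 \pmod 3$.

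Choose a slope-stable vector bundle $E$ of rank three on $S_0$ with determinant
$\OO(D)$; such bundles exist by \cite[Theorem 5.2.5]{HL}. We deform $\PP(E)$ and
$\OO(1,1)$ as the sextic moves in the space of all smooth sextic forms. The
obstructions to deforming $\PP(E)$ as a Severi--Brauer scheme lie in
$H^2(S_0,\mathcal{E}nd_0E)$, where $\mathcal{E}nd_0E$ is the sheaf of trace-free
endomorphisms. This group is Serre dual to $H^0(S_0,\mathcal{E}nd_0E)$, which is
zero because $E$ is stable. The obstructions to deforming a linearized line
bundle on $W_0$ lie in
$$H^2(W_0,\OO)^\tau=H^2(S_0,\OO)^\iota=H^2(\PP^2,\OO)=0 .$$
Both objects therefore extend over the formal neighbourhood of our sextic. By
Grothendieck's existence theorem and Artin approximation \cite{Artin}, they
extend over a connected \'etale neighbourhood $(\Lambda,0)$. This gives (1).

The Severi--Brauer scheme $Q_\lambda$ has a class in $H^2(S_\lambda,\mu_3)$,
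which is locally constant in $\lambda$. At $\lambda=0$ it equals $\pm D$. Since
$\Lambda$ is connected, it is not a multiple of $h$ for any $\lambda$. A very
general double plane branched along a sextic has Picard group $\Z h$. For such
$\lambda$, the Kummer sequence shows that the class of $Q_\lambda$ is nonzero in
$\Br(S_\lambda)$. This group injects into $\Br(\C(S_\lambda))$, which proves
(2).
\end{proof}

Put $\mathcal{L}_k=\mathcal{L}\otimes\OO(kh)$. For an invariant section $s_+$
and an anti-invariant section $s_-$ of $\mathcal{L}_k$ on $W_\lambda$, the
subscheme
$$Z=\{s_+=s_-=0\}\subset W_\lambda$$
is preserved by $\tau$. We will take $Y_u$ to be a resolution of $Z/\tau$.

The rank of $E$ exceeds the dimension of $S_0$, so a general section of a
sufficiently positive twist of $E$ vanishes nowhere. Fix a line subbundle
$E'\subset E$ obtained in this way. It determines a $\tau$-invariant section
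$$\sigma=\{(s,E'_s,E'_{\iota(s)}) : s\in S_0\}$$
of $W_0\to S_0$. The next lemma shows that $Z$ can contain $\sigma$ without
acquiring singularities. This is the reason for taking two sections of opposite
parity.

\begin{lemma}
\label{lem:smooth}
Let $k$ be sufficiently large. Let $s_+$ and $s_-$ be general among the
invariant and anti-invariant sections, respectively, of $\mathcal{L}_k$ on $W_0$
that vanish on $\sigma$. Then $Z$ is smooth of dimension four.
\end{lemma}

\begin{proof}
Push $\mathcal{I}_\sigma\otimes\OO(1,1)$ forward to $\PP^2$, and split the result
into its invariant and anti-invariant parts. For large $k$, both parts become
globally generated after twisting by $\OO(k)$. So any value that a local section
of either parity takes at a point of $W_0$ is also taken by a global section of
that parity. The same holds for differentials at a point where all local
sections of that parity vanish. We may therefore count conditions in local
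coordinates.

Trivialize $E$ locally so that $E'$ is spanned by the first basis vector $e_1$.
A section of $\OO(1,1)$ vanishing on $\sigma$ has the form $x^{\mathsf{T}}M(s)y$,
where $M$ is a $3\times3$ matrix with $M_{11}=0$. The involution replaces $M(s)$
by $M(\iota(s))^{\mathsf{T}}$. Let $R\subset S_0$ be the ramification curve.
Away from $R$, a section of either parity is given by an arbitrary such matrix
on one of the two sheets. Near a point of $R$, choose analytic coordinates
$(t,w)$ with $\iota(t,w)=(t,-w)$. Then
$$s_+=x^{\mathsf{T}}(A+wB)y,\qquad s_-=x^{\mathsf{T}}(B'+wA')y .$$
Here $A,A'$ are symmetric with $A_{11}=A'_{11}=0$, the matrices $B,B'$ are
skew-symmetric, and all entries are otherwise arbitrary functions of $(t,w^2)$.
The fixed locus of $\tau$ is the smooth threefold $\Phi=\{w=0,\ x=y\}$. We check
that $ds_+$ and $ds_-$ are independent at the points of $Z$ in each of four
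strata.

\smallskip
\noindent\textit{Points outside $\sigma\cup\Phi$.} Neither linear system has a
base point here. This is clear away from $R$. Over $R$, the points $x$ and $y$
of $\PP^2$ are distinct. Hence $x^{\mathsf{T}}B'y\neq0$ for some $B'$. Also the
symmetric product $xy$ is not a multiple of $e_1^2$, so
$x^{\mathsf{T}}Ay\neq0$ for some $A$. Bertini's theorem applies.

\smallskip
\noindent\textit{Points of $\sigma\setminus\Phi$.} These lie away from $R$. The
derivatives of $s_+$ and $s_-$ in the directions normal to $\sigma$ form an
arbitrary $2\times4$ matrix. The matrices of rank less than two have
codimension three, while $\sigma$ has dimension two. So a general pair has rank
two at all these points.

\smallskip
At a point of $Z\cap\Phi$, the covectors $ds_+$ and $ds_-$ lie in different
eigenspaces of $\tau$. In the remaining two strata it is therefore enough to show
that both are nonzero.

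\smallskip
\noindent\textit{Points of $\Phi\setminus\sigma$.} Here $x=y$ is different from
$e_1$. The restrictions $s_+|_\Phi=x^{\mathsf{T}}Ax$ have no base point on this
stratum. By Bertini's theorem, $s_+$ cuts out a smooth surface in it, along which
$ds_+\neq0$. Every $s_-$ vanishes on $\Phi$. Its differential vanishes exactly
when $x^{\mathsf{T}}B'=0$ and $x^{\mathsf{T}}A'x=0$. These are three independent
linear conditions, so a general $s_-$ has nonzero differential everywhere on
that surface.

\smallskip
\noindent\textit{Points of $\sigma\cap\Phi$.} This stratum is a curve isomorphic
to $R$. Along it, $ds_+=0$ means $A_{12}=A_{13}=0$, and $ds_-=0$ means
$B'_{12}=B'_{13}=0$. Each is a pair of independent linear conditions, so neither
holds anywhere on the curve for general sections.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:family}]
We first find a pair of sections on $W_0$ for which the generic fibre of
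$Z/\tau\to\PP^2$ has no closed point of odd degree. Write
$L=\C(S_0)=K(\sqrt{q})$, where $q$ is an affine equation of the branch curve.
The generic fibre of $W_0/\tau\to\PP^2$ is the Weil restriction of $\PP^2_L$ to
$K$. The invariant sections of $\OO(1,1)$ over the generic point of $\PP^2$ are
the Hermitian forms in three variables for $L/K$. Choose $a\in K^*$ that is a
unit at the generic point of the branch curve and restricts to a nonsquare on
it. The quaternion class $(q,a)\in\Br(K)$ has nontrivial residue along this
curve, so it is nonzero. Consider the Hermitian forms
$$h_1=x_1\bar{x}_1-a\,x_2\bar{x}_2,\qquad h_2=x_2\bar{x}_2-x_3\bar{x}_3 .$$
Let $K'/K$ have odd degree, so that $L\otimes_KK'$ is a field. A common zero of
$h_1$ and $h_2$ over $K'$ would have all coordinates nonzero. It would then
exhibit $a$ as a norm from $L\otimes_KK'$. This is impossible, since $(q,a)$
remains nonzero over an extension of odd degree. For all large $k$, multiplying
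$h_1$ and $\sqrt{q}\,h_2$ by suitable polynomials gives a pair of global sections
of $\mathcal{L}_k$ on $W_0$, one invariant and one anti-invariant. Call this pair
$u_1$.

Fix $k$ large enough that $u_1$ exists, that Lemma~\ref{lem:smooth} applies, and
that $H^i(W_0,\mathcal{L}_k)=0$ for $i>0$. The last condition holds by Serre
vanishing on $S_0$. After shrinking $\Lambda$ around $0$, the spaces
$H^0(W_\lambda,\mathcal{L}_k)$ form a vector bundle on $\Lambda$. Let $U'$ be its
total space. This is a smooth variety, and splitting a section into its
invariant and anti-invariant parts identifies its points with triples
$u=(\lambda,s_+,s_-)$. We put $S_u=S_\lambda$, and write $Z_u$ for the zero
scheme of $s_+$ and $s_-$. Let $u_0\in U'$ be a point given by
Lemma~\ref{lem:smooth}. Let $U\subset U'$ be the open neighbourhood of $u_0$ over
which the schemes $Z_u$ form a smooth family of relative dimension four.

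For $u\in U$, each fibre of $Z_u\to S_u$ is cut out of $\PP^2\times\PP^2$ by two
forms of bidegree $(1,1)$, so it is nonempty and connected. Thus $Z_u$ is
irreducible. By generic smoothness and adjunction, the generic fibre of
$Z_u\to S_u$ is a sextic del Pezzo surface. Its two contractions are the two
projections, and $\tau$ exchanges them. By Galois descent, the generic fibre
$F_u$ of $Z_u/\tau\to\PP^2$ is a sextic del Pezzo surface over $K$, and its
associated double cover has function field $\C(S_u)$.

The fixed locus of $\tau$ in the family $(Z_u)_{u\in U}$ is smooth over $U$. Blow
it up. On the blowup, the involution fixes exactly a smooth relative divisor, so
the quotient is a smooth projective family $\mathcal{Y}\to U$. It maps to
$\PP^2$, and $Y_u\to\PP^2$ has generic fibre $F_u$. This proves (1). The surface
$\sigma/\tau$ gives a $K$-point of $F_{u_0}$, which proves (2).

For (3), consider the projective family $(Z_u/\tau)$ over all of $U'$, and let
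$\ell$ be the pullback of the class of a line in $\PP^2$. The generic fibre of
$Z_u/\tau\to\PP^2$ has a closed point of odd degree if and only if $Z_u/\tau$
contains an effective two-dimensional cycle whose intersection number with
$\ell^2$ is odd. The relative Chow variety has countably many components. Each
is proper over $U'$, and the intersection number is constant on it. Hence the
points $u$ with this property form a countable union of closed subsets of $U'$.
None of these subsets contains $u_1$. So for very general $u$, every closed
point of $F_u$ has even degree.

Finally, the base change of $F_u$ to $\C(S_u)$ maps to the generic fibre of
$Q_\lambda\to S_\lambda$. For very general $u$, this is a nontrivial
Severi--Brauer surface by Lemma~\ref{lem:deform}, so all its zero-cycles have
degree divisible by three. The same then holds for $F_u$, and $F_u$ has index
six.
\end{proof}

The double covers in Proposition~\ref{prop:family} are K3 surfaces, which have
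covering genus one. To apply Theorem~\ref{thm:criterion}, we pull the family back
along a map of large degree.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $m=n-2\geq2$, and let $c(n)$ be the constant of
Theorem~\ref{thm:criterion}. Choose an integer $N$ with
\begin{equation}
\label{eq:N}
\tag{II}
\gcd(N,6)=1\quad\text{and}\quad 2N-m-1>2c(n).
\end{equation}
Let $f_0,f_1,f_2$ be general forms of degree $N$ on $\PP^m$. Their common zero
locus is smooth of codimension three, and is empty when $m=2$. Let $B$ be the
blowup of $\PP^m$ along this locus, and let $\psi\colon B\to\PP^2$ be the
surjective morphism $(f_0:f_1:f_2)$. Write $H$ for the pullback to $B$ of the
hyperplane class of $\PP^m$, and $\ell$ for the pullback of the class of a line
in $\PP^2$. The exceptional divisor has class $NH-\ell$, so
$$K_B=-(m+1)H+2(NH-\ell)=(2N-m-1)H-2\ell .$$

Take the family $\mathcal{Y}\to U$ of Proposition~\ref{prop:family}. Compose
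$\psi$ with a general automorphism of $\PP^2$. By Kleiman's theorem
\cite{Kleiman}, it is then transverse to both $Y_{u_0}\to\PP^2$ and
$S_{u_0}\to\PP^2$. All these varieties are proper, so after shrinking $U$ around
$u_0$ the same holds for every $u\in U$. Consequently,
$$X_u\coloneqq Y_u\times_{\PP^2}B$$
is a smooth projective family of $n$-folds over $U$. Its members are connected,
because $Y_u\to\PP^2$ has connected fibres. The generic fibre of $X_u\to B$ is
the base change $F'_u$ of $F_u$ to $\C(B)$.

The surface $F'_{u_0}$ has a rational point, so it is rational over $\C(B)$.
Since $B$ is rational, $X_{u_0}$ is rational.

Now let $u$ be very general. We claim that $F'_u$ still has index six. A general
plane in $\PP^m$ misses the centre of the blowup and maps to $\PP^2$ with degree
$N^2$. It defines a closed point of the generic fibre $B_K$ of $\psi$, with a
residue field $K'$ of degree $N^2$ over $K$. A closed point of degree $d$ on
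$F'_u$ gives a $\C(B)$-point of the projective $K$-variety $\Sym^dF_u$. As $B_K$
is regular, the field $\C(B)$ has a valuation ring containing $K$ with residue
field $K'$. By the valuative criterion of properness, $\Sym^dF_u$ has a
$K'$-point. Hence $F_u$ has a zero-cycle of degree $dN^2$. By \eqref{eq:N}, $d$
is divisible by six, as claimed.

The double cover associated to $F'_u$ is birational to
$\widetilde{B}=S_u\times_{\PP^2}B$. This is a smooth projective variety, branched
over $B$ along a member of $|6\ell|$. Its canonical class is the pullback of
$$K_B+3\ell=(2N-m-1)H+\ell .$$
Let $C$ be a general member of a dominant family of curves on $\widetilde{B}$.
The pullback of $H$ has positive degree on $C$, because $\widetilde{B}\to\PP^m$
is generically finite. The pullback of $\ell$ is nef. So \eqref{eq:genus} and
\eqref{eq:N} give
$$2g(C)-2\geq 2N-m-1>2c(n).$$
Thus $\widetilde{B}$ has covering genus greater than $c(n)$.

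Run a minimal model program with scaling for $X_u$ over $B$. It ends with a Mori
fibre space $X'\to B'$ over $B$ \cite[Corollary 1.3.3]{BCHM}. The del Pezzo
surface $F'_u$ has Picard number one, so no step changes the generic fibre, and
$B'\to B$ is birational. Hence $X'\to B'$ has generic fibre $F'_u$, and
Theorem~\ref{thm:criterion} shows that it is birationally superrigid.

It remains to pass to a curve. The points $u$ excluded above lie in a countable
union of proper closed subsets of $U$. Choose an irreducible curve in $U$ through
$u_0$ and a point outside this union, and let $\Gamma$ be its normalization. Only
countably many points of $\Gamma$ map into the union. The pullback of the family
$(X_u)$ to $\Gamma$ has the required properties.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:conic}]
Let $X$ be a fibre as in Theorem~\ref{thm:main}(2). Suppose that some smooth
projective model of $X$ has a fibration whose general fibre is $\PP^1$. A
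relative minimal model program then produces a Mori fibre space of relative
dimension one birational to $X$. No birational map to it from a Mori fibre space
of relative dimension two is square, which contradicts superrigidity.
\end{proof}

\begin{remark}
For $n=4$, the family is simply the pullback of $\mathcal{Y}$ along a general
endomorphism of $\PP^2$ of sufficiently large degree prime to six. The required
degree depends on the constants in Theorem~\ref{thm:Birkar}, and the proof does
not give an explicit value for it.
\end{remark}

The construction does not reach dimension three, because a del Pezzo surface
over the function field of a complex curve always has a rational point. We also
do not know whether a family of smooth Fano varieties of Picard number one and
dimension at least three can have both a rational member and a birationally
superrigid one.

\end{document}
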